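\documentclass[12pt]{amsart}

\usepackage{amsthm,amssymb}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\def\R{{\mathbb R}}
\def\eps{\varepsilon}
\def\ol{\overline}
\def\calH{{\mathcal H}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Convexity of the Gauss map]{Towards the Reilly--Yau conjecture --\\
local and global convexity of the Gauss map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Efimov proved in 1964 that no complete surface in $\R^3$ has Gauss
curvature bounded above by a negative constant \cite{E,KM}. The
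Reilly--Yau conjecture \cite{R,Y} says that no complete hypersurface of
$\R^{n+1}$ has Ricci curvature bounded above by a negative constant. It
holds for entire graphs \cite{Ch}. Smyth and Xavier \cite{SX} proved it
for $n=3$, and for $n\geq4$ when the sectional curvature is bounded on
one side.

We prove the conjecture, in every dimension, for hypersurfaces whose mean
curvature $H$ is uniformly continuous. More generally, it is enough that
$\{H<-T\}$ and $\{H>T\}$ be a positive distance apart for a single number
$T$. This is so, for instance, when $|\nabla H|$ is bounded on the set
$\{|H|<1\}$. The hypothesis puts no limit on the growth of the curvature,
and the immersion need not be proper. See Theorem~\ref{ricci} and
Corollary~\ref{cases}. We do not prove the whole conjecture: hypersurfaces
on which $H$ passes between large values of opposite signs over
arbitrarily short distances are not excluded.

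The result comes from a theorem about all complete hypersurfaces with
nondegenerate indefinite second fundamental form. Smyth and Xavier showed
that such a hypersurface has arbitrarily small positive principal
curvatures somewhere, and arbitrarily small negative ones somewhere. We
show that the two kinds occur at points that are arbitrarily close to each
other and have almost the same normal. See Theorems~\ref{close}
and~\ref{main}. For surfaces this gives a case of a conjecture of Milnor;
see Corollary~\ref{milnor}.

As in Efimov's proof, we argue by contradiction and show that the Gauss
map is a bijection onto a convex set. We first do this over small balls,
by adding a barrier to the support function. We then pass from local to
global convexity in the manner of Tietze and Nakajima \cite{T,N}.
Section~\ref{sec:SX} compares our results with those of \cite{SX}.

\section{The principal curvature theorem}

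Throughout, $M$ is a connected manifold of dimension $n\geq2$ and
$X\colon M\to\R^{n+1}$ is a smooth immersion whose induced metric is
complete. We assume that there is a unit normal field $N\colon M\to S^n$;
this can be arranged by passing to a double cover. The principal
curvatures are the eigenvalues of the operator $A$ defined by
$dN=dX\circ A$, and $H$ is their sum. We write $B(p,\rho)$ for an open
metric ball, in $M$ or in $S^n$.

\begin{Definition}
The hypersurface is a \emph{strict saddle} if, at every point, the
principal curvatures are nonzero and not all of the same sign. In this
case we set
$$ r^+=\max_{\lambda>0}\frac1\lambda, \qquad
   r^-=\max_{\lambda<0}\frac1{|\lambda|}, $$
where $\lambda$ runs over the principal curvatures.
\end{Definition}

On a strict saddle, $N$ is a local diffeomorphism, the functions $r^\pm$
are continuous, and
\begin{equation}\label{basic}
 |dX|\leq\max(r^+,r^-)\,|dN|, \qquad
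 \langle dX,dN\rangle\geq-r^-|dN|^2 .
\end{equation}
No height function $\langle\xi,X\rangle$, $\xi\in S^n$, has a local
maximum; in particular $M$ is not compact. Replacing $X$ by $-X$ and
keeping $N$ interchanges $r^+$ and $r^-$.

For strict saddles, the principal curvature theorem of \cite{SX} says that
$r^+$ and $r^-$ are unbounded. We need it with a rate. The proof combines
the parallel hypersurfaces of \cite{SX} with the convex caps of van
Heijenoort \cite{vH}.

\begin{Proposition}[Linear growth]\label{growth}
Let $M$ be a strict saddle and $p\in M$. There exists $c>0$ such that, for
all large $\rho$, each of $r^+$ and $r^-$ exceeds $c\rho$ somewhere in
$B(p,\rho)$.
\end{Proposition}

\begin{proof}
It is enough to treat $r^-$. Assume that $X(p)=0$ and let $\xi=N(p)$.
Choose $0<\eta<\pi/2$ such that $N$ maps some neighbourhood
$Q\subset B(p,1)$ of $p$ diffeomorphically onto $\ol B(\xi,\eta)$. Let
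$a=4+3\cot\eta$. We suppose that $r^-\leq t/2$ on $U=B(p,7at)$ for some
$t\geq1$, and we derive a contradiction.

Let $Y=X+tN$. Every principal curvature at a point of $U$ satisfies
$1/\lambda+t\geq1/|\lambda|$. So $Y|_U$ is an immersion with normal $N$,
and
$$ |dY|\geq|dX|, \qquad \langle dY,dN\rangle>0 . $$
Hence each critical point of $f=t-\langle\xi,Y\rangle$ in $U$ is a
nondegenerate minimum or maximum. The point $p$ is a minimum, and
$f(p)=0$. For $0<s\leq3t$, let $C_s$ be the component of $p$ in
$U\cap\{f<s\}$. Call $s$ \emph{good} if $C_s$ has compact closure in $U$
and contains no critical point other than $p$. Small values of $s$ are
good. We claim that
\begin{equation}\label{cap}
 C_s\subset\ol B(p,2\pi at) \qquad\text{for every good } s.
\end{equation}

Let $s$ be good. The gradient flow of $f$ shows that the levels
$\Sigma_\sigma=C_s\cap\{f=\sigma\}$, for $0<\sigma<s$, are spheres that
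fill $C_s\smallsetminus\{p\}$. On this set write
$$ N=\cos\theta\;\xi+\sin\theta\;e, $$
where $0<\theta<\pi$ and $e$ is a unit vector orthogonal to $\xi$. The map
$Y$ immerses $\Sigma_\sigma$ in a hyperplane, with normal $e$ and positive
principal curvatures. So $e\colon\Sigma_\sigma\to S^{n-1}$ is a covering.
It has one sheet for small $\sigma$, hence for all $\sigma$. By Hadamard's
theorem on ovaloids, $Y$ embeds $\Sigma_\sigma$ as the boundary of a
convex body in the hyperplane, with outer normal $e$.

Use $(e,\sigma)$ as coordinates on $C_s\smallsetminus\{p\}$. The support
function of this body is $h(e,\sigma)=\langle e,Y\rangle$. Since $N$ is a
local diffeomorphism, $\partial_\sigma\theta\neq0$. Since $\theta\to0$ as
$\sigma\to0$, the angle $\theta$ increases with $\sigma$. From
$\langle N,\partial_\sigma Y\rangle=0$ and
$\langle\xi,\partial_\sigma Y\rangle=-1$ we get
$\partial_\sigma h=\cot\theta$. Thus $h$ is concave in $\sigma$, and the
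bodies, together with the apex $Y(p)$, form a convex set $K$.

Fix $e$. As long as $\theta\leq\eta$, the point $(e,\sigma)$ is in $Q$,
and so $h\leq1+t$. After that, $\partial_\sigma h\leq\cot\eta$. Therefore
$h\leq1+t+3t\cot\eta$. Also $|\langle\xi,Y\rangle|\leq2t$. So $K$ lies in
a Euclidean ball of radius $at$. Given $q\in C_s$, cut $K$ by a
two-dimensional plane through $Y(p)$, $Y(q)$, and an interior point. The
boundary of the section contains an arc in $Y(C_s)$ from $Y(p)$ to $Y(q)$,
of length at most $2\pi at$. Since $|dX|\leq|dY|$, this proves
\eqref{cap}.

Because $C_s=\bigcup_{s'<s}C_{s'}$, completeness and \eqref{cap} imply
that an increasing limit of good values is good. Next, if $s$ is good,
then $\partial C_s$ contains no critical point. Indeed, a minimum is not a
limit of points with smaller values of $f$. A maximum $q\in\partial C_s$
would be surrounded by small level spheres lying in $C_s$; these would be
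the spheres $\Sigma_\sigma$, and $M=C_s\cup\{q\}$ would be compact. So we
can attach a collar to $C_s$ along the gradient flow, and values slightly
larger than $s$ are good, unless $s=3t$.

It follows that $3t$ is good. On $\partial C_{3t}$ we have
$\langle\xi,X\rangle=-2t-t\langle\xi,N\rangle<0$, whereas
$\langle\xi,X(p)\rangle=0$. So $\langle\xi,X\rangle$ has a local maximum,
a contradiction.
\end{proof}

\section{Small principal curvatures of both signs}

For $p,q\in M$, let
$$ D(p,q)=\inf_\gamma\big(\operatorname{length}(X\circ\gamma)
          +\operatorname{length}(N\circ\gamma)\big), $$
where $\gamma$ runs over piecewise smooth paths from $p$ to $q$. This is a
metric that induces the topology of $M$, and it dominates the Riemannian
distance.

\begin{Theorem}\label{close}
Let $M$ be a strict saddle. For all $T>0$ and $\eps>0$ there exist
$p,q\in M$ such that
$$ r^+(p)>T, \qquad r^-(q)>T, \qquad D(p,q)<\eps . $$
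\end{Theorem}

We deduce this from a statement about the behaviour of $r^\pm$ near a
single value of the Gauss map.

\begin{Definition}
A \emph{tract} over $\xi\in S^n$ is a sequence
$W_1\supset W_2\supset\cdots$ in which $W_k$ is a connected component of
$N^{-1}(B(\xi,1/k))$.
\end{Definition}

\begin{Definition}
A continuous function $r\colon M\to[0,\infty)$ is \emph{sublinear} on a
set $W\subset M$ if
$$ \sup_{W\cap B(p,\rho)}r=o(\rho) \qquad\text{as }\rho\to\infty. $$
The choice of $p$ does not matter. A subset of a strict saddle is
\emph{tame} if at least one of $r^+$ and $r^-$ is sublinear on it.
\end{Definition}

Subsets of tame sets are tame. Proposition~\ref{growth} implies that $M$
is not tame. A union of two tame sets need not be tame, because the
sublinear function may be $r^+$ on one and $r^-$ on the other.
Nevertheless, the failure of tameness can be localized:

\begin{Theorem}[Local principal curvature theorem]\label{main}
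Every strict saddle has a tract none of whose members is tame.
\end{Theorem}

\begin{Example}
On the hyperboloid $x^2+y^2-z^2=1$, one of $r^\pm$ equals the distance to
the origin. So in the definition of tameness we cannot replace $o(\rho)$
by $O(\rho)$.
\end{Example}

We shall often use the following standard property of a local
diffeomorphism to $\R^n$ or to $S^n$. Fix a point $p$ of the domain, and
consider the segments (on the sphere, the great arcs of length less than
$\pi$) that start at the image of $p$ and have a lift starting at $p$.
Their endpoints form an open set, and the endpoints of the lifts define a
smooth section over this set. We call it the \emph{radial section}
through $p$.

\begin{proof}[Proof of Theorem~\ref{close}, assuming Theorem~\ref{main}]
Let $(W_k)$ be a tract over $\xi$ with no tame member. Let $P^\pm$ be the
set of points at $D$-distance less than $\eps/2$ from $\{r^\pm>T\}$. These
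sets are open, and both of them meet every $W_k$. Choose $0<\delta<1$ with
$(T+1)\delta<\eps/2$, and choose $k$ with $2/k<\delta$.

Suppose that some $w\in W_k$ lies in neither $P^+$ nor $P^-$. Then
$r^\pm\leq T$ on the open $D$-ball of radius $\eps/2$ about $w$. By
\eqref{basic} and completeness, every great arc of length at most $\delta$
from $N(w)$ lifts to a path that starts at $w$ and stays in this ball. So
the radial section through $w$ is defined on $B(\xi,1/k)$. The image of
$B(\xi,1/k)$ under this section is connected, and it is open and closed in
$N^{-1}(B(\xi,1/k))$, so it is $W_k$. Then $r^\pm\leq T$ on $W_k$, which
is impossible.

Thus $P^+$ and $P^-$ cover the connected set $W_k$. So they have a common
point, and the theorem follows.
\end{proof}

The next two sections contain the proof of Theorem~\ref{main}.

\section{Convexity over a ball}

The Gauss map of a complete hypersurface with positive principal
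curvatures is a bijection onto a convex set \cite{vH,Wu}. We need a
version for a piece of a hypersurface that lies over a ball. Such a piece
is not complete. We make up for this with a barrier at the boundary of the
ball.

\begin{Proposition}[Tame components are convex]\label{local}
Let $M$ be a strict saddle, let $B\subset S^n$ be an open ball of radius
less than $\pi/2$, and let $W$ be a tame component of $N^{-1}(B)$. Then
$N|_W$ is injective and $N(W)$ is convex.
\end{Proposition}

We may assume that $r^-$ is sublinear on $W$ and that $B$ is centred at
the north pole. On $W$, write
$$ N=\frac{(x,1)}{\sqrt{1+|x|^2}}, \qquad X=(F,z), $$
with $x,F\in\R^n$. Central projection identifies $B$ with a Euclidean ball
$\{|x|<b\}$ and takes great arcs to segments. So we must show that the
local diffeomorphism $x\colon W\to\R^n$ is injective and has convex image.

Since $dX$ is orthogonal to $N$, we have $dz=-\langle x,dF\rangle$. Hence
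the function $u=\langle x,F\rangle+z$ satisfies $du=\langle F,dx\rangle$,
and $dF=S\,dx$, where $S$ is the Hessian of $u$ in the local coordinates
$x$. We have
$$ \langle dX,dN\rangle=\frac{\langle S\,dx,dx\rangle}{\sqrt{1+|x|^2}},
   \qquad |dN|^2\leq\frac{|dx|^2}{1+|x|^2}, $$
so \eqref{basic} gives $S\geq-r^-I$.

Let
$$ \beta(x)=-\log(b^2-|x|^2), \qquad \psi(x)=|x|^2+\beta(x). $$
Then $\Hess\beta\geq d\beta\otimes d\beta$. For $t\geq1$, define on $W$
$$ v_t=\frac ut+\psi(x), \qquad G_t=\frac Ft+\nabla\psi(x), \qquad
   P_t=\frac St+\Hess\psi(x). $$
We have $dv_t=\langle G_t,dx\rangle$ and $dG_t=P_t\,dx$, and
\begin{equation}\label{positive}
 P_t\geq I+d\beta\otimes d\beta \qquad\text{wherever } r^-\leq t .
\end{equation}
Fix a point $p\in W$.

\begin{Lemma}[Lifting a large ball]\label{lift}
Let $\Gamma\subset W$ be compact and let $L>0$. For every sufficiently
large $t$ there is an open set $U\subset W$, containing $\Gamma$ and $p$,
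on which \eqref{positive} holds, and such that the radial section of
$G_t|_U$ through $p$ is defined on the closed ball of radius $L$ about
$G_t(p)$.
\end{Lemma}

\begin{proof}
The set $\Xi=\{\beta\leq\beta(x(p))+L\}$ is a compact subset of
$\{|x|<b\}$. Let
$$ m=\max_\Xi\|\Hess\psi\|, \qquad C=(1+b)(1+m)L . $$
These numbers do not depend on $t$. Let $U=W\cap B(p,2Ct)$. For large $t$
we have $\Gamma\subset U$ and, by sublinearity, $r^-\leq t$ on $U$. So
$G_t|_U$ is a local diffeomorphism.

Consider a path in $U$ that starts at $p$, is defined for a time at most
$L$, and satisfies $\dot G_t=e$ for a constant unit vector $e$. By
\eqref{positive},
$$ |\dot x|^2+\dot\beta^2\leq\langle P_t\dot x,\dot x\rangle
   =\langle e,\dot x\rangle\leq|\dot x| . $$
So $|\dot x|\leq1$ and $|\dot\beta|\leq1$, and $x$ remains in $\Xi$.
Therefore
$$ |\dot F|=t\,|e-(\Hess\psi)\dot x|\leq(1+m)t, \qquad
   |\dot X|\leq(1+b)|\dot F| . $$
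The path thus remains in $W\cap\ol B(p,Ct)\cap x^{-1}(\Xi)$. This subset
of $U$ is compact, because $M$ is complete and $W$ is closed in
$N^{-1}(B)$. So the path continues up to time $L$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{local}]
Let $q_0,q_1\in W$. Choose a compact path connected set $\Gamma\subset W$
that contains $p$ and neighbourhoods of $q_0$ and $q_1$. Choose $\eta>0$
such that $x(\Gamma)$ contains the closed balls of radius $\eta$ about
$x(q_0)$ and $x(q_1)$. Choose $m_0$ such that $|v_t|\leq m_0$ and
$|G_t|\leq m_0$ on $\Gamma$ for all $t\geq1$. Finally, choose $L>2m_0$
such that
\begin{equation}\label{L}
 \eta(L-m_0)-m_0>(2b+1)m_0 .
\end{equation}

Take $t$ and $U$ from Lemma~\ref{lift}. Let $\Delta$ be the closed ball of
radius $L$ about $G_t(p)$, and let $\sigma\colon\Delta\to U$ be the radial
section. The set $G_t(\Gamma)$ lies in the interior of $\Delta$. By
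uniqueness of lifts of paths, $\sigma\circ G_t$ is the identity on
$\Gamma$.

Define the Legendre transform
$$ \varphi(y)=\langle x(\sigma(y)),y\rangle-v_t(\sigma(y)),
   \qquad y\in\Delta . $$
Its gradient is $x\circ\sigma$ and its Hessian is $P_t^{-1}$. So $\varphi$
is strictly convex and $x\circ\sigma$ is injective. In particular, if
$q_0\neq q_1$ then $x(q_0)\neq x(q_1)$.

For $q\in\Gamma$, the tangent plane to the graph of $\varphi$ at $G_t(q)$
gives
$$ \varphi(y)\geq\langle x(q),y\rangle-v_t(q)
   \qquad\text{for all } y\in\Delta . $$
Letting $x(q)$ run over the two balls of radius $\eta$, we get
$\varphi(y)\geq\langle x(q_i),y\rangle+\eta|y|-m_0$ for $i=0,1$. So every
point $x_*$ of the segment $[x(q_0),x(q_1)]$ satisfies
$$ \varphi(y)-\langle x_*,y\rangle\geq\eta|y|-m_0 . $$
The left hand side is thus at least $\eta(L-m_0)-m_0$ on $\partial\Delta$.
At the centre of $\Delta$ it equals
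$\langle x(p)-x_*,G_t(p)\rangle-v_t(p)$, which is at most $(2b+1)m_0$. By
\eqref{L} it has an interior minimum $y$, and there $x(\sigma(y))=x_*$.
Hence $x(W)$ contains the segment.
\end{proof}

\section{Proof of the local principal curvature theorem}

In this section $M$ is a strict saddle, and we assume, for a
contradiction, that
\begin{equation}\label{assume}
 \text{every tract has a tame member.}
\end{equation}
The size of the corresponding ball may depend on the tract, and $N$ need
not be proper. So we pass from local to global convexity by lifting
triangles, an argument that is familiar from the study of developing maps
\cite{Ca}.

\begin{Lemma}[Convexity over a hemisphere]\label{hemisphere}
Let $\calH\subset S^n$ be an open hemisphere. Any two points in the same
component of $N^{-1}(\calH)$ are joined by a lift of a great arc in
$\calH$.
\end{Lemma}

\begin{proof}
Identify $\calH$ with an affine space by central projection. Let
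$p\in N^{-1}(\calH)$, take $N(p)$ as the origin, and let
$\sigma\colon E\to M$ be the radial section through $p$, with
$E\subset\calH$. The set $E$ is open and star shaped. We show that it is
convex.

Let $y_0,y_1\in E$ be linearly independent, and let $\Lambda_s$ be the
closed triangle with vertices $0$, $sy_0$, $sy_1$. If
$\Lambda_1\not\subset E$, let $s\in(0,1]$ be the smallest value for which
$\Lambda=\Lambda_s$ is not contained in $E$. The points of
$\Lambda\smallsetminus E$ lie in the relative interior of the side
$J=[sy_0,sy_1]$. Let $\xi$ be the one nearest to $sy_0$.

For large $k$, the ball $B_k=B(\xi,1/k)$ is a convex subset of $\calH$.
The set $E_k=\Lambda\cap E\cap B_k$ is connected, because it lies between
the convex set $(\Lambda\smallsetminus J)\cap B_k$ and its closure. Let
$W_k$ be the component of $N^{-1}(B_k)$ that contains $\sigma(E_k)$. These
components determine a tract. By \eqref{assume} and
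Proposition~\ref{local}, for large $k$ the map $N$ takes $W_k$
diffeomorphically onto an open convex set $C$. Its inverse agrees with
$\sigma$ on $E_k$.

If $\xi$ were in $C$, this inverse would extend the lift of $[0,\xi)$ to
$[0,\xi]$, although $\xi\notin E$. So $\xi\notin C$, and there is an
affine function $l$ with $l(\xi)=0$ and $l>0$ on $C$. Then $l\geq0$ on the
closure of $E_k$, which contains a neighbourhood of $\xi$ in $J$. So $l$
vanishes on $J$. But the points of $[sy_0,\xi)$ near $\xi$ belong to
$E_k\subset C$. This contradiction shows that $E$ is convex.

Consequently, if two points are joined to $p$ by lifts of segments, then
$\sigma$ provides a lift of a segment that joins them to each other. Being
joined in this way is therefore an equivalence relation on
$N^{-1}(\calH)$. Its classes are open, and the lemma follows.
\end{proof}

\begin{Lemma}[Global convexity]\label{global}
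The map $N$ is a diffeomorphism onto an open set $\Omega\subset S^n$ whose
cone $\R_{>0}\,\Omega$ is convex. The boundary $\partial\Omega$ is
nonempty and connected.
\end{Lemma}

\begin{proof}
Fix $p\in M$. The complement $M'$ of the closed discrete set
$N^{-1}(-N(p))$ is connected, since $n\geq2$. Let $V\subset M'$ be the
image of the radial section through $p$. It is open. Let $q\in M'$ be a
limit of points $q_j\in V$, and choose an open hemisphere $\calH$ that
contains $N(p)$ and $N(q)$. For large $j$, the points $p$, $q_j$, and $q$
are in the same component of $N^{-1}(\calH)$. So $q\in V$ by
Lemma~\ref{hemisphere}. Thus $V=M'$.

As $p$ is arbitrary, $N$ is injective, and $\Omega=N(M)$ contains the
short arc between any two of its points that are not antipodal. An open
set with this property that contains an antipodal pair is all of $S^n$.
This is excluded, because $M$ is not compact. So the open cone
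$\R_{>0}\,\Omega$ is convex.

Let $\zeta\in\Omega$. Since the cone is open and convex and does not
contain the origin, it meets each line parallel to $\zeta$ in a half line.
Its boundary is therefore the graph of a finite convex function on
$\zeta^\perp\cong\R^n$. This graph, with the origin removed, is connected,
and its radial projection is $\partial\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Assume \eqref{assume}. Let $Z^\pm$ be the set of those
$\xi\in\partial\Omega$ such that $r^\pm$ is sublinear on the preimage of
some neighbourhood of $\xi$. Both sets are open in $\partial\Omega$. For
$\xi\in\partial\Omega$, the sets $N^{-1}(B(\xi,1/k))$ are nonempty and
connected, by Lemma~\ref{global}, so they form a tract. Hence $Z^+$ and
$Z^-$ cover $\partial\Omega$.

Suppose that $\xi\in Z^+\cap Z^-$. Take a short half-open great arc in
$\Omega$ that ends at $\xi$, parametrized by arclength, and let $\ell(s)$
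be the length of its lift up to time $s$. By \eqref{basic} and
sublinearity, $\ell'\leq C(1+\ell)$ for some constant $C$. So the lift has
finite length and converges in $M$. This puts $\xi$ in $\Omega$, which is
impossible. Thus $Z^+$ and $Z^-$ are disjoint.

Since $\partial\Omega$ is connected, one of these sets, say $Z^-$, is all
of $\partial\Omega$. Cover $\partial\Omega$ by finitely many open balls on
whose preimages $r^-$ is sublinear. The rest of $M$ is compact. So $r^-$
is sublinear on $M$, contrary to Proposition~\ref{growth}.
\end{proof}

\section{Applications}

\begin{Theorem}\label{ricci}
Let $n\geq3$, and suppose that the complete hypersurface
$X\colon M\to\R^{n+1}$ satisfies $\Ric\leq-\kappa$ for a constant
$\kappa>0$. Then
\begin{enumerate}
\item[(a)]
For all $T>0$ and $\eps>0$ there exist $p,q\in M$ with $H(p)<-T$,
$H(q)>T$, and $D(p,q)<\eps$.
\item[(b)]
There is a tract on each member of which neither the positive part nor the
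negative part of $H$ is sublinear.
\item[(c)]
For each $p\in M$ there exists $c>0$ such that, for all large $\rho$, the
ball $B(p,\rho)$ has sectional curvatures greater than $c\rho^2$ and
sectional curvatures less than $-c\rho^2$.
\end{enumerate}
\end{Theorem}

\begin{proof}
By the Gauss equation, every principal curvature $\lambda$ satisfies
\begin{equation}\label{gauss}
 \lambda(H-\lambda)\leq-\kappa .
\end{equation}
So the principal curvatures are nonzero and not all of one sign, and $M$
is a strict saddle. Taking $\lambda=1/r^+$ and $\lambda=-1/r^-$ in
\eqref{gauss}, we get
\begin{equation}\label{H}
 \kappa r^--\frac1{r^-}\;\leq\;H\;\leq\;\frac1{r^+}-\kappa r^+ .
\end{equation}
Now (a) follows from Theorem~\ref{close}, and (b) from
Theorem~\ref{main}.

For (c) we argue as in \cite{SX}. The number of positive principal
curvatures is constant. Suppose that there is just one, $\lambda$, and
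denote the others by $-\mu_1,\ldots,-\mu_{n-1}$. By \eqref{gauss},
$$ \mu_i\Big(\lambda-\sum_{j\neq i}\mu_j\Big)\geq\kappa
   \qquad\text{for all } i. $$
Because $n\geq3$, this gives $\lambda>\mu_j$ for all $j$, and then
$\lambda^2\geq\kappa$. So $r^+$ is bounded, contrary to
Proposition~\ref{growth}. By symmetry, there are at least two principal
curvatures of each sign.

By Proposition~\ref{growth} and \eqref{H}, there is $c'>0$ such that, for
large $\rho$, we have $H\geq c'\rho$ at some point of $B(p,\rho)$. At this
point each positive principal curvature exceeds $H$, by \eqref{gauss}. So
the negative ones add up to less than $-H$. Hence some sectional curvature
is greater than $H^2$, and some sectional curvature is less than
$-H^2/(n-2)$.
\end{proof}

\begin{Corollary}\label{cases}
Let $n\geq3$. The Ricci curvature of a complete hypersurface of $\R^{n+1}$
is not bounded above by a negative constant if any one of the following
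holds.
\begin{enumerate}
\item
The function $\arctan H$ is uniformly continuous.
\item
There exist $a<b$ such that $|\nabla H|$ is bounded on $\{a<H<b\}$.
\item
We have $H=\Psi(X,N)$ for a uniformly continuous function $\Psi$ on
$\R^{n+1}\times S^n$.
\item
Along every smooth divergent curve on which $N$ has a limit, $H$ is
bounded above or bounded below.
\item
The sectional curvature on $B(p,\rho)$ is at most $o(\rho^2)$, or it is at
least $-o(\rho^2)$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Each of (1), (2), and (3) is incompatible with Theorem~\ref{ricci}(a), and
(5) is incompatible with Theorem~\ref{ricci}(c).

For (4), take the tract $(W_k)$ over $\xi$ from Theorem~\ref{ricci}(b).
Choose $p_k\in W_k$ with $(-1)^kH(p_k)>k$, and join $p_k$ to $p_{k+1}$
within $W_k$ so as to obtain a smooth curve. Along it $N\to\xi$, and $H$
is unbounded on both sides. If the curve were not divergent, it would
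accumulate at a point $q\in M$ with $N(q)=\xi$. For large $k$, the
component of $q$ in $N^{-1}(B(\xi,1/k))$ is a relatively compact
neighbourhood of $q$, and it would be $W_k$. This is impossible, since $H$
is unbounded on $W_k$.
\end{proof}

For surfaces with negative Gauss curvature, a conjecture of Milnor says
that completeness forces $\inf|A|=0$; see \cite{KM}, and see the appendix
of \cite{NZZ} for a discussion of its formulation. We obtain this
conclusion under a hypothesis that involves only the region where the
surface is almost minimal.

\begin{Corollary}\label{milnor}
Let $M$ be a complete surface in $\R^3$ with negative Gauss curvature.
Suppose that $H$ is uniformly continuous, or that $|\nabla H|$ is bounded
on $\{|H|<a\}$ for some $a>0$. Then $\inf|A|=0$.
\end{Corollary}

\begin{proof}
Otherwise there exists $c>0$ such that, at each point, some principal
curvature has absolute value at least $2c$. Then $H<-c$ wherever
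$r^+>1/c$, and $H>c$ wherever $r^->1/c$. By Theorem~\ref{close}, the sets
$\{H<-c\}$ and $\{H>c\}$ are nonempty and at distance zero. Each of the
two hypotheses rules this out.
\end{proof}

\section{The results of Smyth and Xavier}\label{sec:SX}

We recall the two theorems of \cite{SX} that are closest to ours.

\begin{Theorem}[\cite{SX}]\label{SX1}
If a complete oriented hypersurface of $\R^{n+1}$ has both positive and
negative principal curvatures, then the infimum of the positive ones and
the supremum of the negative ones are both zero.
\end{Theorem}

\begin{Theorem}[\cite{SX}]\label{SX2}
Consider a complete hypersurface of $\R^{n+1}$ with negative Ricci
curvature. If $n=3$, or if $n\geq4$ and the sectional curvature omits some
real value, then $\inf|A|=0$.
\end{Theorem}

\begin{Remark}\
\begin{itemize}
\item
Theorem~\ref{SX1} allows principal curvatures to vanish, and ours do not.
For strict saddles, which include all hypersurfaces of negative Ricci
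curvature, Theorems~\ref{close} and~\ref{main} are stronger: they produce
small curvatures of the two signs in the same place.

\item
Smyth and Xavier use a single parallel hypersurface, so they need a bound
on $r^+$, or on $r^-$, over all of $M$. We allow the sign and the bound to
depend on the tract. That one sign serves for all tracts is a conclusion,
which comes from the connectedness of $\partial\Omega$.

\item
The values of the sectional curvature form an interval, so the hypothesis
of Theorem~\ref{SX2} for $n\geq4$ is a bound on one side. As far as the
Reilly--Yau conjecture is concerned, this case is contained in
Corollary~\ref{cases}(5), which needs only Proposition~\ref{growth}. Cases
(1)--(4) rest on Theorem~\ref{main}. On the other hand, the conclusion of
Theorem~\ref{SX2} is stronger than that of Corollary~\ref{cases}.

\item
By \eqref{H}, if $\Ric\leq-\kappa$ then $r^+$ and $r^-$ cannot both exceed
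$\kappa^{-1/2}$ at the same point. So the full conjecture would follow if,
under this curvature hypothesis, the two points of Theorem~\ref{close}
could be taken to be equal. Our argument does not give this.
\end{itemize}
\end{Remark}

\end{document}
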